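\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ve}{\varepsilon}
\newcommand{\Oi}{O(\varepsilon^{\infty})}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On the Dirichlet Problem for Einstein Metrics}
\author{Claude}
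\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a closed Riemannian manifold $(\Sigma^n,\gamma)$, $n\ge 3$, is isometric to the boundary of a compact Einstein manifold if and only if $\Sigma$ is null-cobordant. Thus, when the topology of the interior is left free, the Dirichlet problem for the Einstein equations is solvable for all smooth boundary metrics. Solutions exist for every sufficiently negative Einstein constant, and their sectional curvature is almost constant. In particular, every closed Riemannian $3$-manifold bounds a compact Einstein $4$-manifold.
\end{abstract}

\maketitle

\section{Introduction.}

Let $\Sigma=\Sigma^n$ be a closed manifold, not necessarily connected or orientable, and let $\gamma$ be a smooth Riemannian metric on $\Sigma$. This paper concerns the existence of a compact Riemannian manifold $(M^{n+1},g)$ with $\partial M=\Sigma$, smooth up to the boundary, such that
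\begin{equation}\label{e1.1}
Ric_g=\lambda g,\qquad g|_{T\Sigma}=\gamma .
\end{equation}
This is the Dirichlet problem for the Einstein equations, the question from which Anderson's study \cite{An} of Einstein manifolds with boundary starts.

For $n=2$ the metric $g$ has constant curvature, and \eqref{e1.1} contains the Weyl problem. Its hyperbolic version with convex boundary was solved by Labourie and Schlenker \cite{La,S2}; see also \cite{CS}. For $n\ge3$, the general theory is local. Anderson showed that the map $g\mapsto\gamma$ is not Fredholm, and that one obtains an elliptic problem by prescribing instead the conformal class $[\gamma]$ and the mean curvature. An and Huang \cite{AH} studied the generic invertibility of the latter problem. Schlenker \cite{S1} solved \eqref{e1.1} near metrics of pinched negative curvature with convex umbilic boundary. The analogous problem at conformal infinity is solvable near non-degenerate solutions \cite{GL,Bi,Le}, but is obstructed in general \cite{GH}. Arbitrary boundary metrics have been extended when the Einstein equations are replaced by curvature inequalities \cite{Lo,SWW,WZ}. To our knowledge, no existence theorem for \eqref{e1.1} with arbitrary $\gamma$ has been available for $n\geq 3$, even for $\Sigma=S^3$ and with $M$ and $\lambda$ left free.

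The main result is that the only obstruction is the topological one.

\begin{theorem}\label{t1.1}
Let $(\Sigma^n,\gamma)$, $n\ge3$, be a closed Riemannian manifold such that $\Sigma$ bounds a compact smooth manifold. Then there is $\lambda_0<0$ such that for every $\lambda\le\lambda_0$, the problem \eqref{e1.1} has compact connected solutions $(M,g)$ of arbitrarily large volume.

Given $\eta>0$, one may choose $\lambda_0$ and the solutions so that the sectional curvatures of $g$ lie between $(1+\eta)\lambda/n$ and $(1-\eta)\lambda/n$.
\end{theorem}

No smallness, genericity, symmetry or curvature condition is placed on $\gamma$, and the boundary metric is attained exactly. Thom's computation of the unoriented cobordism ring gives the following consequences.

\begin{corollary}\label{c1.2}
Let $n\ge3$.
\begin{enumerate}
\item A closed Riemannian $n$-manifold is the boundary of a compact Einstein manifold if and only if its Stiefel--Whitney numbers vanish. In particular, this holds for every closed Riemannian $3$-manifold and every metric on $S^n$.
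\item Any two cobordant closed Riemannian $n$-manifolds are joined by a compact connected Einstein cobordism inducing the given metrics.
\end{enumerate}
\end{corollary}

The manifold $M$ in Theorem \ref{t1.1} depends on $\gamma$ and $\lambda$. We do not solve \eqref{e1.1} on a prescribed manifold, or for a prescribed value of $\lambda$. It is also essential to the method that the boundary is \emph{concave}, in contrast to \cite{La,S1,S2}.

\medskip

We outline the proof. Rescale so that $\lambda=-n$ and the boundary metric is $\ve^{-2}\gamma$, with $\ve$ small. In \S3 we build an almost Einstein collar $\Sigma\times[0,\infty)$ which expands away from its boundary. We also set up an elliptic boundary value problem whose small solutions solve \eqref{e1.1}. It is a lower order modification of Anderson's problem, in the spirit of G\"unther's treatment \cite{Gu} of isometric embeddings. The main task is then to close off the end of the collar, whose conformal infinity is arbitrary, with errors which the Einstein operator can absorb. Such errors must be concentrated near submanifolds of positive codimension; this is made precise in \S2.

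The end is closed in three stages. First, hyperbolic handles are attached at infinity until the boundary at infinity is diffeomorphic to the conformal boundary of an arithmetic hyperbolic manifold (\S4, \S6). This is a smooth form of the hyperbolization of Charney and Davis \cite{CD}, combined with slowly varying metrics as in Ontaneda's work \cite{O}. The surgery at infinity extends the boundary connected sum of \cite{MP}.

The conformal structure is then still far from flat. The second stage (\S5) corrects it, and contains the main new idea. As in Nash's $C^1$ embedding theorem \cite{Na}, the discrepancy is a finite sum of forms $a\,dz^2$. Each of these is reproduced by inserting a dense array of thin M\"obius lenses. The edges of the lenses give cone singularities with angle close to $2\pi$, like those of Gromov and Thurston \cite{GT}; cf.~\cite{FP,HJ} for Einstein metrics on their manifolds.

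Finally, subgroup separability \cite{BHW} caps off the resulting hyperbolic ends (\S7). This is reminiscent of Brooks' theorem \cite{Br} in dimension $3$. No covering of the collar is taken at any stage, so $\Sigma$ occurs exactly once in $\partial M$.

\section{Almost Hyperbolic Metrics.}

Throughout, $n\ge3$ and
$$\alpha=\frac1{12n},\qquad \mu=\frac\alpha2 .$$
We write $\Delta=\dv\nabla$ on functions, $\delta^*V=\frac12\cL_Vg$, and $\beta(h)=-\dv h+\frac12d\tr h$. Let $L=\Delta_L+2n$, where $\Delta_L$ is the Lichnerowicz Laplacian. Three facts about $L$ on hyperbolic $(n+1)$-manifolds will be used.
\begin{enumerate}
\item[(L1)] $\int\langle Lh,h\rangle\ge(n-1)\int|h|^2$ for $h$ of compact support \cite{K}.
\item[(L2)] On $\HH^{n+1}$, the Green kernel of $L$ and its derivatives are $O(e^{-sr})$ at large distance $r$, for every $s<n$ \cite[Ch.~5]{Le}.
\item[(L3)] On a conformally compact hyperbolic manifold with defining function $\rho$, the map $L:\rho^sC^{k+2,1/2}\to\rho^sC^{k,1/2}$ is an isomorphism for $0<s<n$. This follows from (L1) and \cite[Thm.~C, Prop.~D]{Le}.
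\end{enumerate}

Let $e(g)$ be the pointwise sum of the norms of $Rm_g-Rm_{-1}$ and its first three covariant derivatives, where $Rm_{-1}$ is the tensor of constant curvature $-1$. A pair $(g,t)$, consisting of a metric and a smooth function, is \emph{admissible} on a region if
\begin{equation}\label{e2.1}
|dt|\le3,\qquad \Delta t\ge\tfrac12,
\end{equation}
\begin{equation}\label{e2.2}
e(g)\le e^{-\alpha t}
\end{equation}
there. Set $\|h\|_{k,\mu}=\sup_x e^{\mu t(x)}\|h\|_{C^{k,1/2}(B(x,1))}$, where balls are lifted by the exponential map if necessary. The next result plays the role of a maximum principle for $L$.

\begin{lemma}\label{l2.1}
There are constants $R,C,\eta_0>0$, depending only on $n$, with the following property. If $B(x,R)$ is relatively compact in the interior, and \eqref{e2.1} and $e(g)\le\eta_0$ hold on it, then
$$e^{\mu t(x)}\|h\|_{C^{2,1/2}(B(x,1))}\le C\|Lh\|_{0,\mu}+\tfrac12\|h\|_{2,\mu}.$$
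\end{lemma}

\begin{proof}
Suppose not. Take counterexamples with $R,C\to\infty$ and $\eta_0\to0$, lift them by the exponential map, and normalize. By the Schauder estimates, they subconverge to a non-zero solution of $Lh=0$ on $\HH^{n+1}$ with $|h|\le2w$. Here $w$ is the limit of $e^{-\mu(t-t(x))}$. By \eqref{e2.1}, $|d\log w|\le3\mu$ and $\Delta w\le-\frac\mu4w$ weakly.

Let $\bar w(r)$ be the mean of $w$ over the sphere of radius $r$ about any given point. Then $p=\bar w'/\bar w$ is bounded and $p'+np\coth r\le-\mu/4$. Hence $\bar w(r)\le Ce^{-\mu r/4n}$. Apply Green's formula to $h$ multiplied by a cutoff at radius $r$. By (L2) and interior estimates, the value of $h$ at the center is $O(e^{(n-s)r}\bar w(r))$ for every $s<n$. Thus $h=0$, a contradiction.
\end{proof}

A pair $(g,t)$ is \emph{asymptotically hyperbolic} (AH) along a closed boundary $S$ at infinity if $y=e^{-t}$ is a smooth defining function for $S$, the metric $y^2g$ extends smoothly to $S$, and $|dy|_{y^2g}=1$ on $S$. The conformal class induced on $S$ is the conformal infinity. Since $e(g)=O(y)$ and $\Delta t\to n$, such a pair is admissible near $S$.

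A \emph{$T$-modification} of an AH pair replaces a neighborhood of $S$ contained in $\{t>T\}$ by a new piece, on which the pair is admissible and $t>T$. The new piece may have different topology and additional components. The result is required to be smooth and again AH, with a compact conformal compactification if the original had one. A $T$-modification followed by a $T'$-modification, $T'\ge T$, is a $T$-modification.

\begin{lemma}\label{l2.2}
Let $(g,t)$ and $(g',t')$ be AH pairs with the same conformal infinity. For every $T$, there is a $T$-modification of $(g,t)$ which is isometric to $(g',t')$ near infinity.
\end{lemma}

\begin{proof}
The collars may be identified so that $g'-g=O(y)$, with all covariant derivatives, and $t'-t$ is smooth up to $S$. Interpolate linearly between the pairs, using a cutoff $\chi(\log y)$ with small derivatives which is supported where $y$ is small. Then $e(g)=O(y)$, while $|dt|$ and $\Delta t$ remain close to $1$ and $n$.
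\end{proof}

\section{The Boundary Value Problem on a Collar.}

Fix $(\Sigma,\gamma)$, and put $\gamma^\ve=\ve^{-2}\gamma$ for $0<\ve\le1$. Let $\kk$ be the space of Killing fields of $\gamma$, with the supremum norm $\|\kappa\|$ of $\gamma^\ve$. As $\kk$ is finite dimensional, $\|\kappa\|^2\vol\Sigma\le C\int|\kappa|^2$, with $C$ independent of $\ve$. The shape operator is $A=\nabla\nu$, where $\nu$ is the \emph{inward} unit normal, and $H=\tr A$.

Let $g_0$ be a background metric inducing $\gamma^\ve$ on the boundary $\Sigma$, with normal $\nu_0$. For $g=g_0+h$, put $V=\beta_{g_0}(g)$ and $e^{2u}=\frac1n\tr_{\gamma^\ve}g^T$, where $g^T=g|_{T\Sigma}$. Consider the following system for $h$ and $\kappa\in\kk$:
\begin{gather}
Ric_g+ng+\delta_g^*V=0,\label{e3.1}\\
V=\kappa,\qquad g^T=e^{2u}\gamma^\ve,\qquad H^2-|A|^2=n(n-1)+e^{-2u}(s_{\gamma^\ve}-u)\quad\text{on }\Sigma,\label{e3.2}\\
\int_\Sigma h(\nu_0,\kappa')=0\quad\text{for all }\kappa'\in\kk.\label{e3.3}
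\end{gather}
Here $s$ denotes scalar curvature, and $V$ is viewed as a vector field via $g$. Write the system as $\Phi(h,\kappa)=0$. Let $\cP$ be its linearization at $(0,0)$, and $\cP_0$ the linearization of \eqref{e3.1}--\eqref{e3.2} with $\kappa=0$. The interior operator is $\frac12L$.

When $A=I$, the leading part of the linearized third boundary condition is $2(n-1)H'$. So, up to lower order and finite rank terms, this is the problem of prescribing the conformal class and mean curvature in the Bianchi gauge. By \cite[Prop.~3.1]{An}, it is elliptic, and has index $0$ on compact manifolds. The same then holds for $A$ near $I$.

All backgrounds below have uniformly bounded geometry near $\Sigma$. Constants may depend on $\gamma$.

\begin{lemma}\label{l3.1}
Suppose the manifold is compact, and that $e(g_0)$, $|A_{g_0}-I|$ and $\|h\|_{C^{2,1/2}}$ are sufficiently small. If \eqref{e3.1}--\eqref{e3.2} hold, then $Ric_g=-ng$ and $g^T=\gamma^\ve$.
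\end{lemma}

\begin{proof}
The Bianchi identity gives $\nabla^*\nabla V-Ric(V)=0$. Since $Ric<0$, the maximum principle and local estimates give $\|V\|_{C^1}\le C\|\kappa\|$. The Gauss equation and \eqref{e3.1} show that the scalar curvature of $g^T$ is $H^2-|A|^2-n(n-1)+O(|\nabla V|)$. By \eqref{e3.2}, this means
\begin{equation}\label{e3.4}
-2(n-1)\Delta u-(n-1)(n-2)|du|^2+u=O(|\nabla V|).
\end{equation}
Hence $\|u\|_{C^1}\le C\|\kappa\|$. Since $V=\kappa$ is tangent to $\Sigma$, integration by parts gives
\begin{equation}\label{e3.5}
-2\int_\Sigma\delta^*V(\nu,\kappa)=\int\big(|\nabla V|^2-Ric(V,V)\big)+\int_\Sigma A(\kappa,\kappa)\ \ge\ \frac12\int_\Sigma|\kappa|^2 .
\end{equation}
On the other hand, $\delta^*V(\nu,\kappa)=-Ric(\nu,\kappa)$ and $\cL_\kappa g^T=2\kappa(u)g^T$. The Codazzi equation and $\int\kappa(u)=\frac1n\int\dv\kappa=0$ therefore give
$$\Big|\int_\Sigma\delta^*V(\nu,\kappa)\Big|=(n-1)\Big|\int_\Sigma(H-n)\,\kappa(u)\Big|\le C\sup|H-n|\int_\Sigma|\kappa|^2 .$$
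It follows that $\kappa=0$, and so $V=0$ and $u=0$.
\end{proof}

Next we construct the collar. For $g=dt^2+\ve^{-2}\gamma_t$ and $A=\frac12\gamma_t^{-1}\dot\gamma_t$, the equation $Ric_g=-ng$ reads
\begin{gather}
\dot A+HA=nI+\ve^2Ric_{\gamma_t},\label{e3.6}\\
H^2-|A|^2=n(n-1)+\ve^2s_{\gamma_t},\label{e3.7}\\
\dv_{\gamma_t}(HI-A)=0.\label{e3.8}
\end{gather}
At $\ve=0$, the equations \eqref{e3.6}--\eqref{e3.7} can be solved at each point of $\Sigma$. One has $H=n\coth n(t+t_0)$, and the trace-free part $\mathring A$ is a constant multiple of $1/\sinh n(t+t_0)$; the limiting case is $A=I$. Write a conformal class as $[q]=[\gamma e^\sigma]$, with $\sigma$ a trace-free symmetric endomorphism. The solution with $\gamma_0=\gamma$ and $[\gamma_t]\to[q]$ as $t\to\infty$ has initial values
$$H=n\cosh l,\qquad \mathring A=\frac{n\sinh l}{2l}\,\sigma,\qquad\text{where } l=\frac12\sqrt{\frac n{n-1}}\,|\sigma|.$$
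Put
$$\cW(\gamma,q)=\int_\Sigma\cosh l\ dv_\gamma .$$
Its derivative with respect to $\gamma$ is $(HI-A)/2(n-1)$. By diffeomorphism invariance, \eqref{e3.8} holds at $t=0$ exactly when the identity is a critical point of $\phi\mapsto\cW(\gamma,\phi^*q)$.

At such a point, let $\cJ Z$ be the variation of the left side of \eqref{e3.8} at $t=0$ under $q'=\cL_Zq$. Equivalently, it is the variation under $\gamma'=-\cL_Z\gamma$. Then $\cJ$ is a multiple of the Hessian, so it is self-adjoint, and $\kk\subset\ker\cJ$. Let $\cD Z$ be the trace-free part of $\gamma^{-1}\cL_Z\gamma$. For $q=\gamma$, the operator $\cJ$ is a multiple of $\cD^*\cD$. Thus $\cJ$ is uniformly elliptic for $q$ near $\gamma$. If all conformal Killing fields of $\gamma$ are Killing, one may take $q=\gamma$ in the next lemma.

\begin{lemma}\label{l3.2}
There are classes $[q]$, arbitrarily $C^\infty$-close to $[\gamma]$, for which the identity is a critical point of $\phi\mapsto\cW(\gamma,\phi^*q)$ and $\ker\cJ=\kk$.
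\end{lemma}

\begin{proof}
We may assume $\Sigma$ is connected. Let $G\supset K$ be the identity components of the conformal and isometry groups of $\gamma$. Take $q=\gamma e^{\tau\sigma}$, with $\sigma$ fixed and $\tau\to0$. At $\tau=0$, the functional has a Morse--Bott minimum along $G$. The Lyapunov--Schmidt reduction gives a function on compact subsets of $G/K$ of the form $\vol\Sigma+c\tau^2E_\sigma+O(\tau^3)$, $c>0$, where
$$E_\sigma(\phi)=\min_Z\int|\sigma+\cD Z|^2\,dv_\phi,\qquad dv_\phi=\phi_*dv_\gamma .$$
It suffices to find $\sigma$ for which $E_\sigma$ has a non-degenerate critical point on $G/K$. Indeed, this persists for small $\tau$, and one then pulls $q$ back by the critical diffeomorphism.

Now $E_\sigma(\phi)=\int\langle P_\phi\sigma,\sigma\rangle dv_\phi$, where $P_\phi$ is a smooth family of pseudodifferential projections of order $0$. The principal symbol at $\xi$ is the projection onto the trace-free endomorphisms annihilating $\xi$; these are non-zero as $n\ge3$. Let $z$ be a local coordinate and $b$ a compactly supported field of such endomorphisms for $\xi=dz$. Then, as $\Lambda\to\infty$,
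$$E_{\sigma+\sqrt2\,b\cos\Lambda z}\ \longrightarrow\ E_\sigma+\int|b|^2dv_\phi\quad\text{in }C^2_{loc}(G/K).$$
By a partition of unity, $E_\sigma+\int f\,dv_\phi$ is thus a $C^2_{loc}$ limit of functions $E_{\sigma'}$, for every smooth $f>0$.

The map $\phi\mapsto dv_\phi$ is an immersion of $G/K$, since a divergence-free conformal field is Killing. By Sard's theorem, $E_\sigma+\int f\,dv_\phi$ is Morse on a given compact set for suitable arbitrarily small $f>0$. If $G$ is compact, its maximum is the required critical point.

Otherwise $\gamma$ is conformal to the round sphere \cite{F}. As $\phi$ diverges in $G$, the measures $dv_\phi$ subconverge to a point mass. Choosing $Z$ with $\sigma+\cD Z=0$ at that point shows that $E_\sigma(\phi)\to0$. So if $E_\sigma\not\equiv0$, its maximum set is compact, and the same argument applies on a compact neighborhood of it.
\end{proof}

Fix such a class $[q]$. For small $\ve$, take $\mathring A$ at $t=0$ from the formula above for the pair $(\gamma,\phi^*q)$, and determine $H$ near $n$ by \eqref{e3.7}. The left side of \eqref{e3.8} is always orthogonal to $\kk$. By Lemma \ref{l3.2} and the implicit function theorem, \eqref{e3.8} at $t=0$ then has a smooth solution $\phi$ near the identity, depending smoothly on $\ve^2$.

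Solve \eqref{e3.6} with these initial data as a formal series in $\ve^2$. The linearization at $A=I$ is $\dot B+nB+(\tr B)I$, and $n>2$. Hence each coefficient of $A-I$ is $O(e^{-2t})$, and each coefficient of $e^{-2t}\gamma_t$ converges at this rate, with all derivatives. The Bianchi identity propagates \eqref{e3.7}--\eqref{e3.8} to all orders. Borel summation gives a metric $g_\ve=dt^2+\ve^{-2}\gamma_t$ on $\Sigma\times[0,\infty)$ with
\begin{equation}\label{e3.9}
\gamma_0=\gamma,\qquad Ric_{g_\ve}+ng_\ve=O(\ve^\infty e^{-2t}),\qquad e^{-2t}\gamma_t=q_\ve+O(e^{-2t}),
\end{equation}
with all derivatives. Here $\Oi$ means $O(\ve^j)$ for every $j$. Moreover, $e(g_\ve)$ and $A-I$ are as small as we please if $q$ is close to $\gamma$ and $\ve$ is then taken small.

Give the target of $\cP$ the norm $\|\cdot\|_{0,\mu}$ in the interior and the natural H\"older norms on $\Sigma$. Lemma \ref{l2.1} and the Schauder estimates near $\Sigma$ give, uniformly in $\ve$,
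\begin{equation}\label{e3.10}
\|h\|_{2,\mu}\le C\Big(\|\cP_0h\|+\sup_{t\le R+2}|h|\Big).
\end{equation}
The last term cannot be dropped uniformly, since $\Sigma$ can slide relative to infinity. The next lemma shows that this is a low frequency effect.

\begin{lemma}\label{l3.3}
On $\R^n\times[0,\infty)$ with the metric $g=dt^2+e^{2t}|dx|^2$, every solution of $\cP_0h=0$ with $\|h\|_{2,\mu}<\infty$ is independent of $x$.
\end{lemma}

\begin{proof}
After convolution in $x$, we may assume all $x$-derivatives of $h$ obey the same bound. The field $\beta(h)$ is a bounded solution of $(\nabla^*\nabla+n)V=0$ vanishing on the boundary, so it is zero. Thus $h$ is an infinitesimal Einstein deformation, and the linearization of \eqref{e3.4} gives $h^T=0$ at $t=0$.

Integrating from $t=\infty$, one finds $\hat Z=\varphi\partial_t+Z$ of length $O(e^{-\mu t})$ with
$$h-\cL_{\hat Z}g=e^{2t}a_{ij}dx^idx^j,\qquad a=O(e^{-\mu t}).$$
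The linearization of \eqref{e3.8} says that $\dv a-d\tr a$ is independent of $t$, hence zero. That of \eqref{e3.7} then gives $\tr a=0$. So $a$ is transverse-traceless, and by \eqref{e3.6} the functions $a_{ij}$ are $g$-harmonic.

At $t=0$ we have $a=-\cL_Z|dx|^2-2\varphi I$, so $\dv\cD Z=0$. As $Z$ is bounded, it is constant. Hence $\varphi=0$ and $a=0$ at $t=0$, and $a\equiv0$ by the maximum principle. Finally, $\hat Z$ is the unique bounded solution of $(\nabla^*\nabla+n)\hat Z=0$ with these constant boundary values, so it is independent of $x$.
\end{proof}

\begin{proposition}\label{p3.4}
Let $q$ be as in Lemma \ref{l3.2} and sufficiently close to $\gamma$. There is $c$ such that for all small $\ve$, on the background $g_\ve$,
$$\|h\|_{2,\mu}+\|\kappa\|\le\ve^{-c}\,\|\cP(h,\kappa)\|$$
whenever the left side is finite.
\end{proposition}

\begin{proof}
If not, there is a sequence $\ve\to0$ along which $\|h\|_{2,\mu}+\|\kappa\|=1$ and $\cP(h,\kappa)=\Oi$.

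\emph{Step 1: the gauge.} For $\kappa\in\kk$, let $\tilde\kappa$ be the bounded solution of $\nabla^*\nabla V-Ric(V)=0$ with boundary value $\kappa$. It is $O(e^{-nt})$ by the maximum principle, so it satisfies \eqref{e3.5}. The linearized Bianchi identity gives $\beta(h)=\tilde\kappa+\Oi$. The linearized Gauss and Codazzi equations, used exactly as in Lemma \ref{l3.1}, give $\kappa=\Oi$ and $h^T|_\Sigma=\Oi$. Hence $\cP_0h=\Oi$, and $h$ is an infinitesimal Einstein deformation up to $O(\ve^\infty e^{-\mu t})$.

\emph{Step 2: high frequencies.} For a compactly supported cutoff $\chi$, let $\Pi_\chi$ be a semiclassical pseudodifferential operator on $\Sigma$ with parameter $\ve$ and symbol $\chi(|\xi|_\gamma)$, cf.~\cite{Z}. It acts slice by slice on the components of $h$, normalized by powers of $\ve e^{-t}$. Fix a small $\xi_0>0$, to be chosen in Step 3, and $\chi_0$ supported in $[0,\xi_0)$ and equal to $1$ near $0$. For $q$ close to $\gamma$ and $\ve$ small, all $k$ satisfy
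\begin{equation}\label{e3.11}
\|k\|_{2,\mu}\le C\Big(\|\cP_0k\|+\sup_{t\le R+2}|\Pi_{\chi_0}k|\Big).
\end{equation}
Indeed, by \eqref{e3.10}, a sequence of counterexamples with $q\to\gamma$ and $\ve\to0$ has a pointed limit as in Lemma \ref{l3.3} which is non-zero on $\{t\le R+2\}$. The limit is independent of $x$, so it is fixed by the limit of $\Pi_{\chi_0}$. This is a contradiction.

Let $\chi$ and $\chi'$ equal $1$ near $[0,\xi_0]$, with $\chi=1$ near the support of $\chi'$. The symbol calculus gives $\Pi_{\chi_0}(1-\Pi_\chi)=\Oi$, and
$$\|[\cP_0,\Pi_\chi]h\|\le C\ve\|(1-\Pi_{\chi'})h\|_{2,\mu}+\Oi .$$
Apply \eqref{e3.11} to $(1-\Pi_\chi)h$ and iterate over nested cutoffs. This gives $h=\Pi_\chi h+\Oi$.

We may therefore replace $h$ by $\Pi_\chi h$. All estimates of size $\Oi$ then hold with any number of $x$-derivatives. Also, any field $f$ obtained from $h$ by differentiation, multiplication by smooth coefficients and integration in $t$ satisfies
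\begin{equation}\label{e3.12}
\ve^2\|f\|_{H^{s+2}(\Sigma,\gamma)}\le C\xi_0^2\|f\|_{H^s(\Sigma,\gamma)}+\Oi .
\end{equation}

\emph{Step 3: low frequencies.} Choose the bounded field $\hat Z=\varphi\partial_t+Z_t$, with $\varphi=0$ at $t=0$ and $Z_t\to0$ as $t\to\infty$, such that $h-\cL_{\hat Z}g_\ve=\ve^{-2}\gamma_ta$ is tangent to the slices. Then $a$ tends to a multiple of $I$ as $t\to\infty$. Write $Z_0=Z+\kappa_0$, with $\kappa_0\in\kk$ and $Z\perp\kk$. Then $\gamma a=-\cL_Z\gamma+\Oi$ at $t=0$. Put
$$|a|_s=\sup_t\big(\|a\|_{H^s}+e^{\mu t}\|\dot a\|_{H^s}\big).$$

Let $a_Z$ be the variation of the explicit $\ve=0$ solution under $\gamma'=-\cL_Z\gamma$, with $[q]$ fixed. It solves the linearization of \eqref{e3.6}, together with that of \eqref{e3.7} at $t=0$, with $a(0)$ given and $\mathring a(\infty)=0$. For $q=\gamma$, this is the equation $\ddot a+n\dot a+(\tr\dot a)I=0$ with $a(0)$, $\tr\dot a(0)$ and $\mathring a(\infty)$ prescribed. This problem is uniquely solvable, also with a source of size $e^{-\mu t}$. The same holds, with uniform bounds, for $q$ near $\gamma$.

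The linearized equations for $a$ differ from those for $a_Z$ by the variations of the terms $\ve^2Ric$ and $\ve^2s$, and by changes of size $O(\ve^2)$ in the coefficients. Using also the linearization of \eqref{e3.8} at $t=0$, we obtain for $s=\pm1$
\begin{equation}\label{e3.13}
|a-a_Z|_s+\|\cJ Z\|_{H^{s-1}}\le C\ve^2|a|_{s+2}+C_q\ve^2|a|_s+\Oi .
\end{equation}
Here $C$ is independent of $q$ and $\xi_0$, and $|a_Z|_1\le C\|Z\|_{H^2}$.

Take $s=1$ and use \eqref{e3.12}. If $\xi_0$ is small, uniform ellipticity of $\cJ$ gives
$$|a|_1+\|Z\|_{H^2}\le C\|Z\|_{L^2}+\Oi .$$
Now take $s=-1$. Since $\ker\cJ=\kk$,
$$\|Z\|_{L^2}\le C_q\|\cJ Z\|_{H^{-2}}\le C_q\ve^2\|Z\|_{L^2}+\Oi .$$
Hence $Z$ and $a$ are $\Oi$. As $\beta(h)=\Oi$, the maximum principle gives $\hat Z=\tilde\kappa_0+\Oi$, and so $h=2\delta^*\tilde\kappa_0+\Oi$. Then \eqref{e3.3} and \eqref{e3.5} give $\kappa_0=\Oi$. Thus $\sup|h|=\Oi$, which contradicts \eqref{e3.10}.
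\end{proof}

\section{Surgery at Infinity.}

A \emph{hyperbolic end} over a closed manifold $P$ is a hyperbolic metric $g_E=\rho^{-2}(d\rho^2+c_\rho)$ on $P\times(0,\rho_0)$, with $c_\rho$ smooth and even up to $\rho=0$. A \emph{cap of depth $\rho_1$} is a compact hyperbolic manifold $F$, together with an isometry from a neighborhood of $\partial F$ onto $P\times(\rho_1/2,\rho_1]$. The cap may be disconnected, and may have closed components.

For $v\in\R^m$, let $g_S$ be the unit round metric in the angular variables. Given an angle $\theta$, which is always $0$ unless $m=2$, put
$$\Theta=(1+\theta/2\pi)^2,\qquad c^\theta=c_{|v|}+|dv|^2+(\Theta-1)|v|^2g_S .$$
With $\rho=|v|$, the metric $c^\theta$ is conformal to $g_E+\Theta g_S$. It is conformally flat, with cone angle $2\pi+\theta$ along $P$.

Fix a closed Riemannian manifold $(S^n,q)$. Suppose that for a sequence $\ell\to0$ the following data are given. Here $\eta=\ell^{3\alpha}$, and the implied constants are independent of $\ell$.
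\begin{enumerate}
\item[(S1)] A closed submanifold $P\subset S$ of codimension $m\ge1$, a tubular neighborhood $P\times\{|v|<3\ell\}$, and a hyperbolic end over $P$. In local coordinates $(p,v)$ on balls of radius $3\ell$, the matrices of $q$ and $c_0$ and their inverses are $O(1)$. Their derivatives of order $j\ge1$ are $O(\eta\ell^{-j})$.
\item[(S2)] A symmetric form $k$ on $S\setminus P$ with $|\nabla^jk|=O(\eta d^{-j})$ for $j\ge0$. Here $d$ is a smoothing of $\min(|v|,2\ell)$, equal to $|v|$ for $|v|\le\ell$ and to $2\ell$ outside the tube.
\item[(S3)] A locally constant function $\theta=O(\eta)$ on $P$.
\end{enumerate}
These conditions hold, with $k=0$ and $\theta=0$, for any fixed $P$, tubular neighborhood and end.

\begin{proposition}\label{p4.1}
Let an AH pair with conformal infinity $(S,[q])$ and a number $T$ be given. For $\ell$ small, there is a cutoff $\chi$ on $S$, supported in the tube and equal to $1$ near $P$, with the following property.

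Let $F$ be any cap of sufficiently small depth $\rho_1$, over which $\theta$ extends as a locally constant function of size $O(\eta)$. Then there is a $T$-modification whose conformal infinity is
\begin{equation}\label{e4.1}
\big(S\setminus\{|v|<\rho_1\},\ [(1-\chi)(q+k)+\chi c^\theta]\big)\ \cup\ \big(F\times S^{m-1},\ [g_F+\Theta g_S]\big).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{l2.2}, we may start from $y^{-2}(dy^2+q)$ and $t=-\log y$. Put $\rho=(y^2+d^2)^{1/2}$. Let $\chi_1=\chi_1(y/d)$ be a fixed cutoff, equal to $1$ for $y\le d/2$ and to $0$ for $y\ge d$. Let $\chi=\chi(\log\rho)$ equal $1$ for small $\rho$ and $0$ for $\rho\ge\rho_*$, with all derivatives in $\log\rho$ of size $O(\eta)$. Here $\rho_*<\ell^3$ is chosen after $\ell$. Define
$$g=y^{-2}\Big(dy^2+(1-\chi)(q+\chi_1k)+\chi\big(c_\rho+|dv|^2+\chi_1(\Theta-1)|v|^2g_S\big)\Big).$$

A metric of this form with constant coefficients is hyperbolic. So $e(g)$ is bounded by the derivatives of the coefficients with respect to $y\partial_y$ and $y\partial_x$. Those falling on $\chi$, $\chi_1$, $k$ or $|v|^2g_S$ are $O(\eta y/\rho)$, and so are those falling on $c_\rho$ if $\rho_*$ is small. Hence
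\begin{equation}\label{e4.2}
e(g)\le C(y+\eta y/\rho).
\end{equation}

To define $t$, let $|v|_*$ be the quotient norm on $TS/TP$ induced at $(p,0)$ by the metric $(1-\chi)q+\chi(c_0+|dv|^2)$. Put $\hat\rho=(y^2+|v|_*^2)^{1/2}$, which is comparable to $\rho$ in the tube. Choose $\psi$ with $0\le\psi'\le1$ and $\psi''\to0$ as $\ell\to0$, such that
$$\psi(\log\hat\rho)=0\ \text{ for }\hat\rho\ge\ell^{3/2},\qquad \psi(\log\hat\rho)=\log\hat\rho+T_1\ \text{ for }\hat\rho\le\ell^2 .$$
Then $\frac32|\log\ell|\le T_1\le2|\log\ell|$. Set
$$t=-\log y+\psi(\log\hat\rho),$$
where the last term is taken to be $0$ outside the tube.

When the coefficients are frozen, one computes
$$\Delta(-\log y)=n,\qquad |d\log\hat\rho|=y/\hat\rho,\qquad \Delta\log\hat\rho=-(n-m)y^2/\hat\rho^2 .$$
Therefore $|dt|\le2+o(1)$ and $\Delta t\ge m-o(1)$, which gives \eqref{e2.1}. Also
$$e^{-\alpha t}\ge\max\big(y^\alpha,\ C^{-1}\ell^{2\alpha}(y/\rho)^\alpha\big).$$
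Since $\eta=\ell^{3\alpha}$, \eqref{e2.2} follows from \eqref{e4.2}. On the modified region, $t\ge|\log\ell|-C>T$.

Where $\chi=1$, substitute $y=\rho/\cosh r$ and $|v|=\rho\tanh r$. This gives
\begin{equation}\label{e4.3}
g=\cosh^2\!r\ g_E+dr^2+\sinh^2\!r\,\big(1+(\Theta-1)\chi_1\big)g_S,\qquad t=T_1+\log\cosh r,
\end{equation}
where $\chi_1$ now depends only on $r$ and vanishes near $r=0$. Replace the part $\{\rho\le\rho_1\}$ by $F\times\R^m$, using \eqref{e4.3} with $g_F$ in place of $g_E$. The new piece is locally isometric to the old one, so it is admissible. On closed components of $F$ the same computation applies: $e(g)=O(\eta)$, with support in $1\le\sinh r\le2$, and $\Delta t\ge1-O(\eta)$. The resulting pair is AH, with conformal infinity \eqref{e4.1}.
\end{proof}

\begin{remark}\label{r4.2}
(a) Suppose $q+k=c+\sigma$, where $c$ is conformally flat on $S\setminus P$ and conformal to $c^\theta$ in the tube. Then \eqref{e4.1} is the class of $c'+(1-\chi)\sigma$, where $c'$ represents the flat conformal structure obtained by gluing $F\times S^{m-1}$ to $c$.

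(b) There is an exact version of the surgery. Let $X$ be a conformally compact hyperbolic manifold, and $E$ a totally geodesic end in $X$ with trivial normal holonomy and embedded boundary $P$ at infinity. Near $P$, the metric of $X$ is \eqref{e4.3} with $\theta=0$. Inserting $F\times\HH^m$ gives another conformally compact hyperbolic manifold, whose conformal infinity is the structure $c'$ of (a). We call this \emph{attaching $F$ to $X$}.
\end{remark}

\section{Arithmetic Ends.}

Let $\K=\mathbb Q(\sqrt2)$. For a finite set $J$, let $\HH_J$ be the hyperbolic space of the form $-\sqrt2x_0^2+\sum_{i\in J}x_i^2$. Let $\Gamma_J$ be the group of its isometries with entries in $\Z[\sqrt2]$ which are congruent to the identity modulo $3$. This is a torsion-free cocompact lattice. Objects defined over $\K$ are called \emph{rational}. We use the following facts.
\begin{enumerate}
\item[(A1)] Rational totally geodesic subspaces are dense, as are rational rotations about a rational subspace of codimension $2$. Rational isometries commensurate $\Gamma_J$. The stabilizer in $\Gamma_J$ of a rational subspace acts cocompactly on it. It acts trivially on the normal directions, since a root of unity congruent to $1$ modulo $3$ equals $1$.
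\item[(A2)] Convex cocompact subgroups of $\Gamma_J$ are separable, by a theorem of Bergeron, Haglund and Wise \cite{BHW}. Let $\Gamma'$ have finite index in the stabilizer of a rational subspace $\HH'$, possibly $\HH_J$ itself, and let $G\subset\Gamma'$ be convex cocompact. By Scott's criterion \cite{Sc}, every compact subset of $\HH'/G$ embeds in a finite cover of $\HH'/\Gamma'$.
\end{enumerate}
Removing the set $\{\rho>\rho_1\}\subset\HH'/G$ from such a cover, one sees that the union of the ends of $\HH'/G$ has caps of arbitrarily small depth.

In this section, $\Gamma=\Gamma_J$ with $|J|=n+1$. A conformally flat $n$-manifold is \emph{arithmetic} if it is the whole conformal infinity of a conformally compact hyperbolic manifold, possibly disconnected, which covers $\HH^{n+1}/\Gamma$. A closed conformal manifold is \emph{reducible} if every AH pair with this conformal infinity has, for every $T$, a $T$-modification with arithmetic conformal infinity. To prove reducibility, it suffices to find for every $T$ a $T$-modification with reducible conformal infinity.

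\begin{proposition}\label{p5.1}
If $(S,[c])$ is arithmetic, then every conformal class on $S$ is reducible.
\end{proposition}

The proof uses grafting along round discs. Let $D\subset S$ be a small round $(n-1)$-disc in a M\"obius chart. The complement of the edge $\partial D$ in the round sphere is conformal to $\HH^{n-1}\times\R/2\pi\Z$, with $D=\HH^{n-1}\times\{0\}$. To \emph{graft} by the angle $\theta$, cut along $D$ and insert the lens $\HH^{n-1}\times[0,\theta]$. The result is conformally flat away from the edge, and has the form $c^\theta$ near the edge, for the end of $\HH^{n-1}$. Let $\omega$ be the function on $D$ for which $\omega^{-2}c|_D$ is the Poincar\'e metric. Then $c$ extends continuously over the lens as
\begin{equation}\label{e5.1}
c|_D+\omega^2ds^2,\qquad 0\le s\le\theta .
\end{equation}

A \emph{primitive form} on $S$ is a form $a\,dz^2$, where $z$ is a coordinate function of a chart, whose domain may be disconnected, and $a\ge0$ is smooth with compact support in the chart.

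\begin{lemma}\label{l5.2}
Let $(S,[c])$ be arithmetic, and let $q=c+a\,dz^2+\sigma$, with $a\,dz^2$ primitive and $\sigma\ge0$. For a sequence $\ell\to0$, one can graft $S$ along finitely many disjoint rational discs, by angles of rational rotations, so that the following holds.

There are a diffeomorphism $\Psi$ from the grafted manifold $\hat S$ to $S$, and a metric $\hat c$ representing the grafted structure away from the edges, such that the image $P$ of the edges, the angles $\theta$, and
$$k=\Psi_*\hat c-c-a\,dz^2$$
satisfy {\rm(S1)--(S3)}. In the tube, $\Psi_*\hat c$ is conformal to $c^\theta$.
\end{lemma}

\begin{proof}
Extend $c$ from a neighborhood of the support of $a$ to $\R^n$, so that it is Euclidean outside a compact set. Flowing along the gradient of $z$ gives coordinates $(x,z)$ in which $c=f^2dz^2+c_z$. Then
$$c_1:=c+a\,dz^2=(1+b)^2f^2dz^2+c_z,$$
where $b\ge0$ is smooth with compact support. For a large integer $Q$, put
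$$r=Q^{-2n},\qquad w=r/Q,\qquad \ell=r^2,\qquad\text{so that }\eta=1/Q .$$

\emph{The discs.} Fix a large integer $C_0$, and an injective function $\tau:(\Z/C_0Q\Z)^{n-1}\to[\frac14,\frac34]$ with equally spaced values. Consider the points
$$p=\big(wi,\ w(j+\tau(i))\big),\qquad i\in\Z^{n-1},\ j\in\Z,$$
at which $b>0$. At each of them take a M\"obius chart which is isometric for $c$ at $p$, with uniform bounds. Let $D_p$ be the disc of radius $r$ in this chart which is centered at $p$ and tangent to the level set of $z$.

Then $D_p$ is a graph $z=z(p)+O(r^2)$, with slope $O(r)$. If two centers have $x$-coordinates differing by less than $C_0r$, their heights differ by at least $C^{-1}wQ^{1-n}=C^{-1}r^{3/2}$. So the discs are disjoint, at mutual distances at least $C^{-1}r^{3/2}\gg\ell$.

Regard $\omega_p$ as a function of $x$, extended by $0$. It is uniformly Lipschitz, and
$$\omega_p=\frac1{2r}\big(r^2-|x-x(p)|_p^2\big)_++O(r^2).$$
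The main term has integral $C_nr^n/\sqrt{\det c_z}$, where $C_n$ depends only on $n$. Choose
$$\theta_p=Q^{-n}\,C_n^{-1}\,\big(bf\sqrt{\det c_z}\big)(p).$$
Consider the discs in a single slab $wj\le z\le w(j+1)$. A vertical line meets $O(Q^{n-1})$ of them. Comparing a Riemann sum with the integral gives
\begin{equation}\label{e5.2}
\sum_p\frac{\theta_p\omega_p}{f(p)}=w\big(b+O(\eta)\big),\qquad \sum_p\theta_p|d\omega_p|=O(\eta).
\end{equation}
By (A1), an arbitrarily small perturbation makes the discs and the angles rational, and preserves these properties.

\emph{An almost isometry.} Parametrize each vertical segment of the grafted slab by a function $\zeta$. It increases like $z$ outside the lenses, and like $s\omega_p/f(p)$ across the lens at $p$. By \eqref{e5.1} and \eqref{e5.2}, the grafted metric is $f^2d\zeta^2+c_z+O(\eta)$. The $\zeta$-length of the segment is $w(1+b+O(\eta))$, and its $x$-derivative is $O(\eta)$.

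Map each such segment affinely onto the original one. These maps fit together to a homeomorphism $\Psi_0:\hat S\to(S,c_1)$, which is locally $(1+O(\eta))$-bi-Lipschitz. It is the identity outside a small neighborhood of the support of $a$.

\emph{Smoothing.} Near each lens, identify $\R/(2\pi+\theta)\Z$ linearly with $\R/2\pi\Z$. This gives a chart into $\R^n$, with distortion $1+O(\theta)$, and defines the smooth structure along the edge. In this chart, the coordinates $(p,v)$ near the edge are smooth at scale $r$. The grafted structure has a representative which differs from the Euclidean metric by a term with $j$-th derivatives $O(\theta d^{-j})$.

Away from the lenses, use the M\"obius charts of $S$. The transition maps are $O(\eta)$-close to isometries, in every $C^j$ norm at scale $\ell$. By John's theorem \cite{J}, on each ball of radius $C\ell$ the map $\Psi_0$ is within $O(\eta\ell)$ of an affine isometry.

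Mollify $\Psi_0$ at scale $\ell$ in these charts, and patch by a partition of unity at the same scale. The resulting map $\Psi$ is $O(\eta)$-close to these isometries in every $C^j$ norm at scale $\ell$. It is a local diffeomorphism homotopic to a homeomorphism, hence a diffeomorphism. Patch the local representatives of the grafted structure in the same way to obtain $\hat c$. Then (S1)--(S3) hold.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p5.1}]
Given $q$, scale $c$ so that $q-c>0$. As in \cite{Na}, $q-c$ is a finite sum of primitive forms. We induct on their number, for all arithmetic manifolds at once. If there are none, there is nothing to prove.

Otherwise, write $q=c+a\,dz^2+\sigma$ and apply Lemma \ref{l5.2}, so that $q+k=\Psi_*\hat c+\sigma$. We apply Proposition \ref{p4.1} twice. By Remark \ref{r4.2}(a), each application preserves the form of the conformal infinity: it is a conformally flat metric plus cutoffs of the primitive forms in $\sigma$. It thus suffices to choose the surgeries so that the final flat structure is arithmetic. We describe them for one disc $D$ with angle $\theta$; all discs are treated simultaneously.

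Let $X$ be the cover of $\HH^{n+1}/\Gamma$ with conformal infinity $(S,[c])$. Lift $D$ to the sphere. Its edge bounds a rational subspace $\HH^{n-1}$, and $D$ lies in the boundary of a rational hyperplane $\HH^n\supset\HH^{n-1}$. Let $R$ be the rotation through $\theta$ about $\HH^{n-1}$.

\emph{First surgery, $m=2$.} Choose a finite index subgroup $\Lambda$ of the stabilizer of $\HH^{n-1}$ such that a large ball embeds in $B=\HH^{n-1}/\Lambda$. The complement $B^\circ$ of the ball is a cap for the edge. Apply Proposition \ref{p4.1} with the cap consisting of $B^\circ$ and three closed copies of $B$. The latter are given the angles $-\theta,-\theta,\theta$.

To describe the result, attach $B^\circ$ to $X$ as in Remark \ref{r4.2}(b). This gives a cover $X_1$ of $\HH^{n+1}/\Gamma$. In its conformal infinity $S_1$, the disc has closed up to a two-sided hypersurface $B$. The flat structure produced by the surgery is the union of
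\begin{itemize}
\item the manifold $C_0$, obtained by cutting $S_1$ along $B$ and inserting $B\times[0,\theta]$;
\item products $C_1,C_2,C_3$ of $B$ with circles of lengths $2\pi-\theta$, $2\pi-\theta$, $2\pi+\theta$.
\end{itemize}

\emph{Second surgery, $m=1$.} Since $R$ commutes with $\Lambda$, we have $\Lambda\subset\Gamma\cap R^{-1}\Gamma R$. By (A2), there is a closed manifold $Y=\HH^n/\Lambda'$, with $\Lambda\subset\Lambda'\subset\Gamma\cap R^{-1}\Gamma R$, in which $B$ has an arbitrarily wide collar. The complement $F$ of the collar is a cap for the two ends of $\HH^n/\Lambda$. Call its boundary component on the side of $D$ initial, and the other one terminal. Each hypersurface $B\times\{pt\}$ in the $C_i$ has a neighborhood of the form $c^0$ for such an end.

Use four copies of $F$, arranged as the directed edges
$$C_0\to C_1,\qquad C_0\to C_2,\qquad C_1\to C_3,\qquad C_2\to C_3$$
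of a planar rhombus. At each vertex, the two edges are attached along copies of $B$ whose separation is the interior angle. These angles are $\theta$ at $C_0$ and $C_3$, and $\pi-\theta$ at $C_1$ and $C_2$. At $C_0$, the two copies of $B$ are the faces of the inserted cylinder.

The surgery cuts along these eight hypersurfaces, and glues in one copy of $F$ for each side of each edge. The result is the disjoint union of two conformally flat manifolds, corresponding to the inside and the outside of the rhombus.

The outer one is built from four copies of $F$, from $S_1$ cut along $B$, and from products of $B$ with intervals of lengths $\pi$, $2\pi$, $\pi$. It is the conformal infinity of the following hyperbolic manifold. Take $X_1$ and two copies of $\HH^{n+1}/\Lambda=B\times\HH^2$. Join $X_1$ to the first copy, and the first copy to the second, by attaching $F$ twice. In each case use the ends of $\HH^n/\Lambda$, so that the two attachments to the middle piece are in opposite directions. Since $\Lambda'\subset\Gamma$, the maps of all pieces to $\HH^{n+1}/\Gamma$ fit together to a covering.

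The inner one is built from four copies of $F$ and products of $B$ with intervals of lengths $\theta,\pi-\theta,\theta,\pi-\theta$. Attach two copies of $F$ to a single $B\times\HH^2$: one from the direction $0$ to the direction $\pi$, and one from $\theta$ to $\pi+\theta$. These are arranged like the two edges of a torus with one vertex, whose only face is a rhombus with the same angles and edge directions. So the inner manifold is the conformal infinity of the result. This covers $\HH^{n+1}/\Gamma$, because both $\Lambda'$ and $R\Lambda'R^{-1}$ lie in $\Gamma$.

Thus the final flat structure is arithmetic, and the induction is complete.
\end{proof}

\section{Null-Cobordant Ends.}

We now remove the restriction on the topology of $S$.

\begin{theorem}\label{t6.1}
If $\Sigma^n$ is null-cobordant, then every conformal class on $\Sigma$ is reducible. The modification may be chosen so that all components of the original manifold lie in one component of the new one.
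\end{theorem}

Write $\Sigma=\partial W$, with $W$ compact and connected. A \emph{wall system} on a manifold is a finite family of hypersurfaces $P_i$, $i\in I$, each with a defining function $u_i$ near it. The differentials of the $u_i$ vanishing at any point are required to be independent, also after restriction to the boundary. A handle decomposition is \emph{cubical} if each $k$-handle is $D^J\times D^l$ for some $J\subset I$ with $|J|=k$, where the handle meets only the walls $P_i$, $i\in J$, and these $u_i$ are the coordinates of $D^J$. The attaching maps are required to preserve the $u_i$ near the walls.

\begin{lemma}\label{l6.2}
$W$ has a wall system disjoint from $\Sigma$, and a cubical handle decomposition relative to a collar of $\Sigma$.
\end{lemma}

\begin{proof}
Triangulate $W$ smoothly, and add the cone on $\Sigma$, with vertex $*$. The complement of $*$ is $W$ with an open collar attached. Let $I$ be the vertex set and $b_i$ the barycentric coordinates. The functions $x_i=b_i/\max_jb_j$ identify the complex with a union of faces of $[0,1]^I$. Away from $*$, each cube is smoothly embedded, the $x_i$ are locally Lipschitz, and the vector fields $\xi_i=x_i(1-x_i)\partial_i$ are continuous.

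We first arrange that $x_i$ is smooth near $P_i=\{x_i=\frac12\}$. Mollify $x_i$ there, leaving it unchanged outside $\{\frac13<x_i<\frac23\}$. Since $\xi_j$ and $\xi_jx_i$ are continuous, the new functions $\tilde x_i$ can be taken with $\tilde x_i-x_i$ and $\xi_j(\tilde x_i-x_i)$ uniformly small. On each cube, the Jacobian matrix of $\tilde x$ is then block triangular, with diagonal blocks close to the identity. Since $\tilde x$ preserves faces, it is a diffeomorphism of each cube. Use $\tilde x_i$ as the new coordinates $x_i$. Then $u_i=x_i-\frac12$ defines a wall system.

The field $\xi=\sum(\frac12-x_i)\xi_i$ is tangent to the walls. Choose $\psi$ increasing from $0$ to $1$ on $[0,\frac12]$ and decreasing to $0$ on $[\frac12,1]$, with $\psi'$ vanishing only at $0,\frac12,1$, and there to second order. Then $f_0=\sum\psi(x_i)$ satisfies $\xi f_0>0$ except at the centers of the cubes.

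At the center of a cube with set of directions $J$, choose smooth coordinates $(u,v)$, with $u=(u_i)_{i\in J}$ and the cube given by $v=0$. Put $s=|u|+|v|$. Then
$$\xi u=-\tfrac14u+O(s^2),\qquad \xi v=\tfrac12v+O(s^2),\qquad f_0=|J|+O(s^3).$$
In particular, $\xi(|v|^2-|u|^2)\ge C^{-1}s^2$ near the center. Add to $f_0$ a small multiple $\epsilon$ of a cutoff of $|v|^2-|u|^2$. Then cut off $f_0-|J|$ on a much smaller ball, which changes the $\xi$-derivative by $O(s^3)$. This gives a function $f$ with $\xi f>0$ away from the centers, and $f=|J|+\epsilon(|v|^2-|u|^2)$ near each center.

Near $*$, the collar coordinate $1-b_*$ increases along $\xi$. Using cutoffs in this coordinate, modify $f$ there so that it equals $-1$ on a copy of $\Sigma$, keeping $\xi f>0$. Finally, mollify $f$ away from the centers, preserving this inequality.

The result is a self-indexing Morse function on a copy of $W$. Since $\xi$ is tangent to the walls, the restriction of $f$ to any intersection of walls has no critical points other than the centers. So there is a smooth gradient-like field tangent to the walls, which annihilates $u_i$ near $P_i$ outside small standard handles about the centers. The usual construction of a handle decomposition from this field gives the result, after rescaling the $u_i$.
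\end{proof}

The torus $\T=(\R/\Z)^I$, with walls $\{x_i=\frac12\}$, also has a cubical handle decomposition. It has one handle for each $J\subset I$, and is compatible with the coordinate subtori $\T^J$ through $0$. Let $W_k$ and $\T_k$ be the unions of the handles of index at most $k$, including the collar in the case of $W$. In these manifolds, at most $k$ walls meet at a point.

We define an operation $\cH$ which replaces each core $D^J$ by a manifold $F_J$. Fix $r_0\ll r_1\ll\dots\ll r_n\ll1$, with $r_n$ so small that all the transversality conditions above hold where $|u_i|\le2r_n$. Suppose that, for $|J|\le k$, we have manifolds $E_J$ with smooth proper maps to $\R^J$, where $E_\emptyset$ is a point. Suppose also that $E_J$ is identified with $E_{J\setminus i}\times\R$ over $\{|u_i|>r_{|J|}\}$, consistently for different $i$.

Let $U$ be a manifold in which at most $k$ walls meet at a point. On the open set where $|u_i|<2r_k$ for $i\in J$, and $|u_i|>r_k$ or $u_i$ is undefined for $i\notin J$, the map $(u_i)_{i\in J}$ is a submersion. Form its fiber product with $E_J$. These fiber products glue to a manifold $\cH(U)$. The operation commutes with taking boundaries and submanifolds transverse to the walls, with products by manifolds without walls, and with gluings which preserve the $u_i$ near the walls.

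For $|J|=k+1$, the manifold $\Sigma_J=\cH(\partial D^J)$ is now defined. Let $F_J$ be any compact manifold with boundary $\Sigma_J$. The shell $\{r_{k+1}/2\le|u|\le1\}\subset\R^J$ is a product, compatibly with the $u_i$ near the walls. So we may set
$$E_J=\cH\big(\{|u|\ge r_{k+1}/2\}\big)\cup F_J,$$
and map $F_J$ into the inner ball. This extends $\cH$ to the next level, with $\cH(D^J)\cong F_J$. Consequently, $\cH(W_{k+1})$ is obtained from $\cH(W_k)$ by attaching copies of $F_J\times D^{n-k}$ along framed copies of $\Sigma_J$. The analogous statement holds for $\T$.

\begin{proof}[Proof of Theorem \ref{t6.1}]
Fix an AH pair and $T$. We choose the $F_J$ by induction on $|J|$, so that the following hold for $0\le k\le n$.
\begin{enumerate}
\item[(a)] There is a $T$-modification whose boundary at infinity is diffeomorphic to $\cH(\partial W_k\setminus\Sigma)$.
\item[(b)] $\cH(\T_k)$ is diffeomorphic to the compactification of $X_k=\HH_I/G_k$, where $G_k\subset\Gamma_I$ is convex cocompact. For every $J$, the submanifold $\cH(\T_k\cap\T^J)$ corresponds to the closure of the image $X_k^J$ of $\HH_J$. The coordinate hypersurfaces correspond with their co-orientations.
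\end{enumerate}
For $k=0$, take $X_0=\HH_I$. For (a), add one copy of $\HH^{n+1}$, with $t=T+1+\log\cosh r$, for each $0$-handle.

Assume (a) and (b) for some $k<n$, and let $|J|=k+1$. The boundary of $\T_k\cap\T^J$ is the attaching sphere $\partial D^J$. By (b) and (A1), $\Sigma_J$ is therefore the conformal infinity of $X_k^J=\HH_J/(G_k\cap\Gamma_J)$. This gives a hyperbolic end over $\Sigma_J$. By (A2), it has caps $F_J$ of arbitrarily small depth, lying in finite covers of $\HH_J/\Gamma_J$.

Apply Proposition \ref{p4.1}, with zero perturbation and zero angle, to the framed copies of the $\Sigma_J$ in the boundary at infinity of (a). Their codimension is $n-k\ge1$. If the caps are deep enough, this gives (a) for $k+1$.

The $\Sigma_J$ are also disjoint in $\partial X_k$. If the caps are deep enough, we may attach them to $X_k$ as in Remark \ref{r4.2}(b). The result $X_{k+1}$ again covers $\HH_I/\Gamma_I$. The image of $\HH_{J'}$ in it is $X_k^{J'}$ with the $F_J$, $J\subset J'$, attached.

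The normal framing of $\Sigma_J$ is determined up to homotopy by the co-oriented coordinate hypersurfaces containing it, both in $X_k$ and in $\cH(\T_k)$. By uniqueness of tubular neighborhoods adapted to these hypersurfaces, the diffeomorphism in (b) extends over the new handles. This proves (b) for $k+1$.

Finally, $\partial W_n\setminus\Sigma$ is the union of the attaching spheres of the handles of index $n+1$. So the boundary at infinity in (a), for $k=n$, is a disjoint union of manifolds $\Sigma_J$ with $|J|=n+1$. By (b), each of these is diffeomorphic to the conformal infinity of $X_n^J$, which is arithmetic. Proposition \ref{p5.1} now gives reducibility.

For $|J|=1$, the cap $F_J$ is an arc. Since $W_1$ is connected, the manifold obtained at the stage $k=1$ is connected. All later modifications may be made outside any given compact set, which proves the last statement.
\end{proof}

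\section{Proof of the Main Theorem.}

\begin{proof}[Proof of Theorem \ref{t1.1}]
Choose $q$ as in Proposition \ref{p3.4}, close enough to $\gamma$ for the required pinching. Let $\ve$ be any sufficiently small positive number.

\emph{The background.} For $T$ large, use \eqref{e3.9} to cut off $g_\ve$ in $\{t>T\}$ to $dt^2+\ve^{-2}e^{2t}q_\ve$. This gives an AH pair which is admissible on $\{t>T\}$. Apply Theorem \ref{t6.1}, and then Lemma \ref{l2.2}. We obtain a manifold $X$ with inner boundary $\Sigma$, and a pair $(g_0,t)$, such that:
\begin{itemize}
\item on $\{t\le T\}$ it is the collar $(g_\ve,t)$, and on $\{t>T\}$ it is admissible;
\item near infinity, it is isometric to the ends of a conformally compact cover $X'$ of $\HH^{n+1}/\Gamma$, with $\rho=e^{-t}$ a defining function;
\item $\Sigma$ lies in a single component of $X$.
\end{itemize}
By \eqref{e3.9} and \eqref{e2.2},
\begin{equation}\label{e7.1}
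\|\Phi(0,0)\|\le\Oi+Ce^{-(\alpha-\mu)T}.
\end{equation}

\emph{Solution on $X$.} By Lemma \ref{l2.1}, the estimate \eqref{e3.10} holds on $X$, with a constant independent of $\ve$ and $T$. We claim that for $T$ large, depending on $\ve$,
\begin{equation}\label{e7.2}
\|h\|_{2,\mu}+\|\kappa\|\le\ve^{-c-1}\|\cP(h,\kappa)\|\quad\text{on }X .
\end{equation}
If not, take normalized counterexamples with $T\to\infty$. By \eqref{e3.10}, they subconverge on the collar to a pair $(h,\kappa)$ whose norm is bounded below independently of $\ve$, and for which $\|\cP(h,\kappa)\|\le\ve^{c+1}$. For small $\ve$, this contradicts Proposition \ref{p3.4}.

By (L3) and ellipticity at $\Sigma$, the operator $\cP$ is Fredholm on the weighted spaces. Its index is $0$ by excision, since the index vanishes on compact manifolds and on $X'$. So $\cP$ is invertible.

The second derivative of $\Phi$ is uniformly bounded near $0$. Take $T$ so large that the right side of \eqref{e7.1} is $\Oi$. The inverse function theorem then gives a solution of $\Phi(h,\kappa)=0$, of norm $\Oi$, at which $D\Phi$ is invertible. It is smooth by elliptic regularity.

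Near infinity, $g_0$ is hyperbolic, and $Lh$ is quadratic in $h$ and its derivatives. Applying (L3) on $X'$ repeatedly to a cutoff of $h$ gives $h=O(\rho^s)$, with all derivatives, for every $s<n$. In particular, $h$ lies in every Sobolev space $H^j$. Fix a large $j$.

\emph{Closing the ends.} By (A2), the ends of $X'$ have caps of depth tending to $0$. Gluing these to $X$ gives compact manifolds $(M_i,g_0)$ with boundary $\Sigma$, which contain larger and larger compact subsets of $X$. They are hyperbolic outside a fixed compact set. Their geometry is uniformly bounded, as the caps lie in covers of $\HH^{n+1}/\Gamma$. Let $h_i$ be a cutoff of $h$ to this subset of $X$, extended by zero. Then $\Phi(h_i,\kappa)\to0$ in the Sobolev norms corresponding to $H^j$.

We claim that $\cP_i=D\Phi(h_i,\kappa)$ is uniformly invertible in these norms. Outside a fixed compact set $X_0$, the operator $\cP_i$ is a small perturbation of $\frac12L$. So (L1) and elliptic estimates give, after enlarging $X_0$,
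$$\|k\|_{H^j}\le C\big(\|\cP_i(k,\kappa')\|+\|k\|_{L^2(X_0)}+\|\kappa'\|\big).$$
If there were no uniform lower bound for $\cP_i$, a limit would give a non-zero element $(k,\kappa')$ of the kernel of $D\Phi(h,\kappa)$ on $X$, with $k\in H^j$. Then $Lk=O(\rho^s)$ near infinity, for every $s<n$. By (L1) and (L3), $k=O(\rho^s)$ as well. This contradicts the invertibility of $D\Phi(h,\kappa)$ on the weighted spaces. Since $\cP_i$ has index $0$, the claim follows.

For large $i$, the inverse function theorem now gives a smooth solution of \eqref{e3.1}--\eqref{e3.3} on $M_i$, close to $(h_i,\kappa)$. By Lemma \ref{l3.1}, the resulting metric $g$ satisfies
$$Ric_g=-ng,\qquad g|_{T\Sigma}=\ve^{-2}\gamma .$$
It is $C^2$-close to $g_0$, so its sectional curvatures are as close to $-1$ as required.

Let $M$ be the component of $M_i$ containing $\Sigma$. Its volume tends to infinity with $i$. The metric $\ve^2g$ on $M$ solves \eqref{e1.1} with $\lambda=-n\ve^{-2}$. Since $\ve$ was an arbitrary small number, the theorem is proved.
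\end{proof}

\end{document}
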